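\documentclass{scrartcl}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\def\O{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\cH{\mathcal{H}}
\def\La{\Lambda}
\def\Lt{\otimes^{\mathbf{L}}}
\def\R{\mathbf{R}}
\def\D{\mathbf{D}^b}
\def\sHom{\mathcal{H}om}
\def\sExt{\mathcal{E}xt}
\def\sEnd{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sg}{Sg}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\title{Segal's principle for commutative and noncommutative threefolds}
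\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Birational Calabi--Yau spaces are expected to have equivalent categories of D-branes. We prove a form of this statement in dimension three which allows noncommutative spaces and holds in every characteristic. Suppose that two smooth sheaves of orders on threefolds are related by a birational contraction. If the canonical class is nonpositive on the exceptional curves, then one derived category embeds in the other. If it is zero on them, the categories are equivalent. In particular, birational Calabi--Yau threefolds are derived equivalent over any algebraically closed field, including those of characteristic $2$, $3$ and $5$. The proof uses neither the minimal model program nor Kodaira-type vanishing. The kernel is the largest torsion free extension of the identity whose fibers satisfy a slope inequality.
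\end{abstract}

\tableofcontents

\section{Introduction}

Behind the geometric proof of Orlov's theorem in \cite{Se,Sh} stands a principle of Segal: birational Calabi--Yau spaces that carry the same potential should have the same D-branes. For the zero potential this is a conjecture of Bondal and Orlov \cite{BO}. The basic result is the following.

\begin{thm*}[Bridgeland \cite{Br}]
Birational smooth projective Calabi--Yau threefolds over $\mathbb{C}$ have equivalent derived categories.
\end{thm*}

The spaces that occur as phases of a gauge theory need not be varieties. They can be orbifolds, or sheaves of noncommutative algebras, such as the Clifford algebra attached to an intersection of four quadrics in $\mathbb{P}^7$ \cite{Ku}. Van den Bergh \cite{V2} therefore extended the conjecture to noncommutative resolutions. In dimension three, several cases are known. Bridgeland, King and Reid \cite{BKR} compare a quotient stack with its $G$-Hilbert scheme. Van den Bergh \cite{V1,V2} compares commutative and noncommutative resolutions of an affine singularity, and Iyama, Reiten and Wemyss \cite{IR,IW} compare two noncommutative ones. Chen \cite{Ch} and Kawamata \cite{K1,K2} treat terminal flops and toroidal maps of orbifolds. Each of these arguments takes place over a common contraction. General birational maps are reached by factoring them with the minimal model program.

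We give one construction that needs no contraction and no factorization. To state the result, we fix some terms. The ground field $k$ is algebraically closed, of any characteristic. A \emph{threefold} is a normal, integral, quasi-projective variety of dimension three. A \emph{smooth order} on a threefold $Y$ is a coherent sheaf of $\O_Y$-algebras $\La$ whose stalk at each closed point has depth three and global dimension three. We write $\D(\La)$ for the bounded derived category of coherent right $\La$-modules. The bimodule $\omega_\La=\sHom(\La,\omega_Y)$ is invertible. We say that $K_\La$ is \emph{$\mathbb{Q}$-Cartier} if $\omega_\La^{\otimes r}\cong\La\otimes\cM$ as bimodules, for some $r>0$ and some line bundle $\cM$. For a proper curve $Z\subset Y$ we then put $K_\La\cdot Z=\deg(\cM|_Z)/r$.

\begin{thm}\label{main}
Let $\La$ and $\La'$ be smooth orders on threefolds $Y$ and $Y'$, with $K_{\La'}$ $\mathbb{Q}$-Cartier. Let $U\subset Y$ be an open set with $\dim(Y\setminus U)\le1$. Let $U\to Y'$ be an open immersion such that the closure $\Gamma\subset Y\times Y'$ of its graph is proper over both factors. Assume that $\La|_U$ and $\La'|_U$ are Morita equivalent over $\O_U$. Call a curve in $Y'$ exceptional if it lies in a fiber of $\Gamma\to Y$.
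\begin{enumerate}
\item If $K_{\La'}\cdot Z\le0$ for every exceptional curve $Z$, then there is a fully faithful exact functor $\D(\La)\to\D(\La')$.
\item If $K_{\La'}\cdot Z=0$ for every exceptional curve $Z$, then this functor is an equivalence.
\end{enumerate}
The kernel of the functor is a torsion free sheaf of bimodules on $\Gamma$ that extends the given Morita equivalence.
\end{thm}

Note that $Y'\setminus U$ may contain divisors. So the theorem covers flops, flips, divisorial contractions and crepant resolutions, as well as birational maps for which no factorization is given. Its simplest consequence is the following.

\begin{cor}\label{cy}
Birational smooth projective threefolds with trivial canonical bundle are derived equivalent over any algebraically closed field.
\end{cor}

\begin{rmk}
As far as I know, Theorem \ref{main} is new for general orders even over $\mathbb{C}$, and Corollary \ref{cy} is new in small characteristic. In characteristic $p\ge5$ a birational map of minimal threefolds factors into flops (see \cite[Theorem 2.17]{GY}). A flop of a smooth threefold is smooth in every characteristic \cite{Ta}. Bridgeland's treatment of a single flop also uses the rationality of the contracted singularity. We need none of these facts.
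\end{rmk}

\begin{rmk}
We do not prove Segal's principle in full. The argument is special to dimension three; see Remark \ref{four}. For orders, we do not treat birational maps that contract divisors in both directions, unless both sides can be compared with a third. Also, the hypothesis in (1) cannot be weakened to an inequality between the pullbacks of the canonical classes, by the threefold counterexamples of Zhang and Zhang \cite{ZZ}.
\end{rmk}

Here is the idea. The Morita equivalence is a bimodule on $U$, and it has many coherent extensions to $\Gamma$. We fix an irrational number $b$ and consider the extensions whose fibers over $Y$ have no quotients of slope less than $b$, in a suitable sense. Among them there is a largest one, $P$. Its defining property controls the top cohomology of its derived fibers, and its maximality controls the bottom cohomology. Together these bound the degrees in which two derived fibers have morphisms. In dimension three the bound is just good enough for a depth count on $Y\times Y$ to prove full faithfulness.

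Section \ref{s.orders} collects the facts we need about smooth orders. In Section \ref{s.kernel} we construct $P$, and in Section \ref{s.proof} we prove Theorem \ref{main}. Section \ref{s.app} contains the applications, including the case of a nonzero potential.

\begin{rmk}
Several ingredients are borrowed. Comparing the length of a complex on $Y\times Y$ with the codimension of its support is the method of \cite{BKR,Br}. Logvinenko \cite{Lo} applied it to families that are not moduli spaces. When $Y=Y'$ our kernel is the reflexive bimodule of \cite{IR,IW}. The derived fibers of $P$ resemble the perverse point sheaves of \cite{Br}, and the idea of extending a family inside a tilted heart is in the spirit of \cite{AP}. The proof of Lemma \ref{langton} adapts Langton's argument \cite{La}.
\end{rmk}

\section{Smooth orders and their derived categories}\label{s.orders}

\begin{exmp}
An Azumaya algebra on a smooth threefold is a smooth order. So is a noncommutative crepant resolution of a Gorenstein threefold \cite{V2}. If $G\subset GL_3(k)$ is finite of order prime to the characteristic, then $k[x_1,x_2,x_3]\rtimes G$ is a smooth order on $\mathbb{A}^3/G$. More generally, let $\pi:\mathcal{X}\to Y$ be the coarse space map of a smooth tame orbifold, with $Y$ a threefold. If $V$ is a vector bundle whose fibers contain all irreducible representations of the stabilizers, then $\pi_*\sEnd(V)$ is a smooth order whose modules are the sheaves on $\mathcal{X}$.
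\end{exmp}

\subsection{Duality}

Write $\omega_Y^\bullet$ for the dualizing complex, so that $\omega_Y=\cH^{-3}(\omega_Y^\bullet)$. We do not assume that $Y$ is Cohen--Macaulay. The next lemma is standard; compare \cite{SV,IW}.

\begin{lma}\label{duality}
Let $\La$ be a smooth order on $Y$.
\begin{enumerate}
\item If $S$ is a simple right module, then $\R\sHom_\La(S,\La)=S^\dagger[-3]$ for a simple left module $S^\dagger$. Every simple left module has this form. Consequently
\[ S\Lt_\La-\ \cong\ \R\sHom_\La(S^\dagger,-)[3],\qquad -\Lt_\La S^\dagger\ \cong\ \R\sHom_\La(S,-)[3]. \]
\item The bimodule $\omega_\La$ is invertible. If $M,N\in\D(\La)$ have proper support, then $\Hom(M,N)$ is dual to $\Hom(N,M\otimes_\La\omega_\La[3])$.
\item If $\La'$ is another smooth order on $Y$ and $B$ is an invertible $\O_Y$-central $(\La,\La')$-bimodule, then $\omega_\La\otimes_\La B\cong B\otimes_{\La'}\omega_{\La'}$.
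\end{enumerate}
\end{lma}

\begin{proof}
For $S$ of finite length, $\sExt^i_\La(S,\La)$ vanishes for $i<3$ by the depth condition and for $i>3$ by the condition on global dimension. So $\sExt^3_\La(-,\La)$ is an exact duality on modules of finite length. This gives (1).

A $\La_y$-module of depth three is projective, since dividing it by a system of parameters raises its projective dimension by three. We have $\R\sHom(\La,\omega_Y^\bullet)=\omega_\La[3]$. Thus $\omega_\La$ has depth three, and it is locally projective on both sides. Biduality shows that its endomorphism algebra is $\La$, and that $\La$ is locally a summand of a sum of copies of it. Hence it is invertible. The rest of (2) is Grothendieck duality applied to $\R\sHom_\La(M,N)$.

In (3), both sides are isomorphic to $\sHom(B^{-1},\omega_Y)$.
\end{proof}

\subsection{Kernels}

Let $\La,\La'$ be smooth orders on $Y,Y'$, and let $p,q$ be the projections from $Y\times Y'$. The algebra $A=\La^{op}\boxtimes\La'$ is a maximal Cohen--Macaulay sheaf. Since $k$ is algebraically closed, its simple modules are external products of simple modules. So its stalks have finite global dimension.

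A \emph{kernel} is a bounded coherent complex $P$ of $(\La,\La')$-bimodules on $Y\times Y'$ whose support is proper over both factors. It defines a functor
\[ \Phi_P=\R q_*(-\Lt_\La P):\D(\La)\to\D(\La'), \]
and composition of functors corresponds to convolution of kernels. Put $P^\vee=\R\sHom_A(P,A)$. As for smooth varieties, the right and left adjoints of $\Phi_P$ have kernels
\begin{equation}\label{adjoints}
P^R=P^\vee\otimes_\La\omega_\La[3],\qquad P^L=\omega_{\La'}\otimes_{\La'}P^\vee[3].
\end{equation}
Indeed, $q^!N=\omega_Y^\bullet\boxtimes N$, and coinduction from $\O_Y$ to $\La$ turns $\omega_Y^\bullet$ into $\omega_\La[3]$. This gives the first formula. Applied to $P^L$, the first formula returns $P$, which gives the second.

We write $H^i_\xi$ for the local cohomology of the stalk at a point $\xi$, which need not be closed.

\begin{lma}\label{amplitude}
Let $Q$ be a kernel from $\La$ to itself and let $z=(y_1,y_2)$ be a closed point of $Y\times Y$. Suppose that $T\Lt_\La Q\Lt_\La S^\dagger$ lies in degrees $[a,a']$ for all simple modules $T$ at $y_1$ and $S$ at $y_2$. If $\xi$ is a point of codimension $c$ that specializes to $z$, then
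\[ \cH^i(Q)_\xi=0\ \text{ for } i>a',\qquad H^i_\xi(Q)=0\ \text{ for } i<a+c. \]
\end{lma}

\begin{proof}
By Nakayama's lemma, $Q_z$ is represented by a complex of finitely generated projective $(\La^{op}\boxtimes\La)_z$-modules in degrees $[a,a']$. After localizing at $\xi$, its nonzero terms have depth $c$.
\end{proof}

\section{Construction of the kernel}\label{s.kernel}

In this section and the next we assume the hypotheses of Theorem \ref{main}(1). We refer to case (2) as the \emph{crepant case}.

Let $C=Y\setminus U$ with its reduced structure, and let $j:U\to\Gamma$ be the inclusion. We keep the letters $p,q$ for the projections from $\Gamma$. Viewing $U$ as an open set in both threefolds, we have $p^{-1}(U)=q^{-1}(U)=U$. For a closed point $y\in Y$, the scheme theoretic fiber $\Gamma_y$ is a projective subscheme of $Y'$. Since $\dim(\Gamma\setminus U)\le2$, all fibers have dimension at most two. Over the complement $Y^\circ$ of a finite set, they have dimension at most one.

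Let $B$ be the invertible bimodule on $U$ that gives the Morita equivalence, and put
\[ \cK=j_*B. \]
This is a torsion free quasicoherent sheaf of $(\La,\La')$-bimodules on $\Gamma$.

\subsection{Slopes}

Fix a very ample line bundle $\O(1)$ on $Y'$. If $M$ is a coherent sheaf with proper support of dimension $e\in\{1,2\}$, we write
\[ \chi(M(n))=d\,n^e/e!+c\,n^{e-1}+\cdots \]
and define the \emph{slope} $\mu(M)=c/d$. Then $\mu(M(n))=\mu(M)+n$.

We may assume that every $\La'$-module $M$ of positive dimension supported on a fiber satisfies
\begin{equation}\label{twist}
\mu(M\otimes_{\La'}\omega_{\La'})\le\mu(M),\quad\text{with equality in the crepant case.}
\end{equation}
To arrange this, let $\omega_{\La'}^{\otimes r}\cong\La'\otimes\cM$. Replace $\La'$ by the Morita equivalent order defined by the left progenerator $\bigoplus_{0\le i<r}\omega_{\La'}^{\otimes i}$. By Lemma \ref{duality}(3), this is compatible with the canonical bimodules. The sheaf underlying $M$ becomes $\bigoplus_{0\le i<r}M\otimes\omega_{\La'}^{\otimes i}$, and twisting by $\omega_{\La'}$ replaces the summand $M$ by $M\otimes\cM$. This leaves $d$ unchanged and adds $\cM\cdot\O(1)^{e-1}\cdot[M]$ to $c$. That number is the degree of $\cM$ on an effective sum of exceptional curves, so \eqref{twist} holds.

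Now fix an irrational number $b$.

\begin{dfn}[Negative module]
A coherent $\La'$-module $F$ is \emph{negative} if it is zero, or if it is an $\O_{\Gamma_y}$-module for some $y$ with $\dim\Gamma_y\ge1$ and every nonzero submodule of $F$ has dimension $\dim\Gamma_y$ and slope less than $b$. Let $\cT$ be the class of coherent $\La'$-modules with no nonzero map to a negative module. Let $\cT^\perp$ be the class of modules that receive no nonzero map from $\cT$.
\end{dfn}

The class $\cT$ is closed under quotients and extensions. By \eqref{twist}, negative modules are preserved by $\otimes\,\omega_{\La'}$. Hence $\cT$ is preserved by $\otimes\,\omega_{\La'}^{-1}$, and $\cT^\perp$ is preserved by $\otimes\,\omega_{\La'}$. In the crepant case all three classes are preserved by both twists.

\begin{lma}\label{uniform}
There is an integer $n$ with the following properties.
\begin{enumerate}
\item $H^0(F(-n))=0$ for every negative module $F$.
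\item If $e=\dim\Gamma_y\ge1$ and $M\in\cT$ is an $\O_{\Gamma_y}$-module, then $H^e(M(n))=0$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $e=\dim\Gamma_y\ge1$. Put $A_y=\La'\otimes\O_{\Gamma_y}$ and $D_y=\sHom_\O(\La',\omega_{\Gamma_y})$, where $\omega_{\Gamma_y}$ is the dualizing sheaf. For every $\La'$-module $M$ on $\Gamma_y$ we have
\begin{equation}\label{top}
\Hom_{\La'}(M,D_y)=\Hom_\O(M,\omega_{\Gamma_y})=H^e(M)^*.
\end{equation}
In particular $D_y$ is pure of dimension $e$.

We claim that there is a constant $h$, independent of $y$, with two properties: the nonzero pure $e$-dimensional quotients of $A_y$ have slope at least $-h$, and the nonzero submodules of $D_y$ have slope at most $h$. For each of the finitely many fibers with $e=2$, such bounds come from the Harder--Narasimhan filtration \cite[\S1.6]{HL}. Over $Y^\circ$ the functor $R^1p_*$ commutes with base change. So, by coherence and Serre vanishing, we can choose $h$ with $h^1(A_y)\le h$ and $H^1(A_y(h))=0$ for all $y\in Y^\circ$. A quotient $I$ of $A_y$ then has $\chi(I(h))\ge0$. A submodule $I$ of $D_y$ has $\chi(I)\le h^0(D_y)=h^1(A_y)\le h$. This proves the claim.

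Take $n>h+|b|$. If $F$ is negative on $\Gamma_y$, a nonzero section of $F(-n)$ gives a map $A_y(n)\to F$ whose image has slope at least $n-h>b$. This is impossible, so (1) holds. The module $D_y(-n)$ is negative, so (2) follows from \eqref{top}.
\end{proof}

\subsection{The largest positive lattice}

\begin{dfn}[Positive lattice]
A coherent right $\La'$-module $E$ on $\Gamma$ is \emph{positive} if its fiber $E_y=E\otimes_{\O_Y}k(y)$ lies in $\cT$ for every closed point $y\in Y$. A \emph{lattice} is a coherent sub-bimodule of $\cK$ whose restriction to $U$ is $B$.
\end{dfn}

Positivity is preserved by quotients, by extensions, and by tensoring over $\O_Y$ with a coherent sheaf on $Y$. In particular, if $E$ is a positive submodule of a bimodule, then so is $\La E$.

\begin{prop}\label{lattice}
There is a positive lattice $P$ that contains every positive lattice. The quotient $R=\cK/P$ has no nonzero positive submodule. In the crepant case $\omega_\La\otimes_\La P\cong P\otimes_{\La'}\omega_{\La'}$.
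\end{prop}

\begin{proof}
Let $n$ be as in Lemma \ref{uniform}, and let $V$ be a coherent sheaf on $Y$ that extends $B(-n)$. The module $p^*V\otimes q^*\La'(n)$ is positive by Lemma \ref{uniform}(1). It has a natural map to $\cK$, which is surjective on $U$. The bimodule generated by the image is a positive lattice.

Next we bound all positive lattices at once. Let $E$ be one. Top cohomology commutes with base change, so Lemma \ref{uniform}(2) shows that $R^2p_*E(n)=0$ and that $R^1p_*E(n)$ vanishes on $Y^\circ$. The latter sheaf thus has finite length. Grothendieck duality gives
\[ \R p_*\R\sHom_\O(E(n),\omega_\Gamma^\bullet)\cong\R\sHom_\O(\R p_*E(n),\omega_Y^\bullet). \]
The sheaf $R^1p_*E(n)$ contributes to the right side only in degree $-1$. In degree $-3$ we therefore obtain
\[ p_*\sHom_\O(E(n),\omega_\Gamma)\cong\sHom_\O(p_*E(n),\omega_Y), \]
where $\omega_\Gamma=\cH^{-3}(\omega_\Gamma^\bullet)$ is a torsion free sheaf. The right side is reflexive, and $C$ has codimension at least two. So, over an affine open set $Y_1\subset Y$, every homomorphism $B(n)\to\omega_U$ defined on $U\cap Y_1$ extends to a homomorphism $E(n)\to\omega_\Gamma$ on $p^{-1}(Y_1)$.

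Choose homomorphisms $\lambda_1,\dots,\lambda_s:B(n)\to\omega_U$ on $U\cap Y_1$ that are jointly injective. They do not depend on $E$. They give an embedding $\cK(n)\to(j_*\omega_U)^{\oplus s}$ over $Y_1$, which carries every $E(n)$ into the coherent subsheaf $\omega_\Gamma^{\oplus s}$. Hence the sum $P$ of all positive lattices is coherent. It is then a finite sum, so it is positive.

If $E\subset R$ is a positive submodule, then the preimage of $\La E$ in $\cK$ is a positive lattice. So $E=0$.

Finally, Lemma \ref{duality}(3) identifies $\omega_\La^{-1}\otimes\cK\otimes\omega_{\La'}$ with $\cK$. Thus $E\mapsto\omega_\La^{-1}\otimes E\otimes\omega_{\La'}$ is an order preserving bijection on lattices. In the crepant case this bijection and its inverse preserve positivity, so it fixes $P$.
\end{proof}

\begin{exmp}
If $Y=Y'$ and $\Gamma$ is the diagonal, then every lattice is positive and $P=j_*B$. For the Atiyah flop, let $E\subset\Gamma$ be the exceptional quadric and suppose that $\O(1)$ has degree one on the flopped curve. The fibers of $\O_\Gamma(-aE)$ over $C$ are $\O_{\mathbb{P}^1}(a)$, of slope $a+1$, and one finds $P=\O_\Gamma(-\lfloor b\rfloor E)$. So $b$ plays the role of the integer that indexes the equivalences in \cite{Se}.
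\end{exmp}

\subsection{Families over a curve}

Maximality of $P$ is a statement about submodules of $R$. We need to convert it into a statement about fibers.

\begin{lma}\label{langton}
Let $E$ be a coherent $\La'$-module on $p^{-1}(C)$ with no nonzero positive submodule. Then $E_y$ is negative for all but finitely many $y\in C$.
\end{lma}

\begin{proof}
For a module $M$ with proper support of dimension at most one, over any extension of $k$, write $\chi(M(n))=dn+\chi(M)$ and put
\[ \theta(M)=\chi(M)-bd. \]
The function $\theta$ is additive. Since $b$ is irrational, it vanishes only on the zero module. A submodule $M'\subset M$ has $0\le d(M')\le d(M)$ and $\chi(M')\le h^0(M)$. This has two consequences.

First, $\theta$ attains a maximum on the submodules of $M$. If $G$ attains it, then $\theta\ge0$ on quotients of $G$ and $\theta\le0$ on submodules of $M/G$.

Second, consider a flat family of such modules over an integral curve, and a constant $\theta_0$. The submodules of fibers with $\theta>\theta_0$ have only finitely many Hilbert polynomials. The corresponding $\La'$-quotients form a closed subscheme of a Quot scheme of finite type. So if infinitely many fibers have a submodule with $\theta>\theta_0$, then so does the geometric generic fiber.

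Suppose the lemma fails. Then infinitely many fibers of $E$ over some component $C_0$ of $C$ have a submodule with $\theta>0$. By generic flatness, the same holds for the geometric generic fiber. Let $T$ be a submodule of that fiber which maximizes $\theta$. Then $T\ne0$, and $\theta\ge0$ on its quotients. It is defined over a finite extension $K$ of $k(C_0)$. Let $\pi:\widetilde C\to C_0$ be the normalization in $K$. Extend $T$ to a coherent $\La'$-module $\widetilde T$ on $\widetilde C\times_Y\Gamma$ that is flat over $\widetilde C$. By the second observation with $\theta_0=\theta(T)$, only finitely many fibers of $\widetilde T$ have a quotient with $\theta<0$.

We repair these fibers one at a time. Let $t$ be a uniformizer at such a point, and put $T_0=\widetilde T$. Given $T_i$, let $G_i\subset T_i/tT_i$ maximize $\theta$, let $F_i$ be the quotient, and let $T_{i+1}$ be the kernel of $T_i\to F_i$. Multiplication by $t$ induces
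\[ \tau_i:F_i=T_i/T_{i+1}\longrightarrow T_{i+1}/T_{i+2}=F_{i+1}. \]
The cokernel of $\tau_i$ is a quotient of $T_{i+1}/tT_i=G_i$. Hence
\[ \theta(F_{i+1})-\theta(F_i)=\theta(\coker\tau_i)-\theta(\ker\tau_i)\ge0, \]
with equality only if $\tau_i$ is an isomorphism. The numbers $\theta(F_i)$ are nonpositive and lie in the discrete set $\mathbb{Z}-b\{0,\dots,d(T)\}$. So the $\tau_i$ are isomorphisms from some index $i_0$ on.

It follows that $T_{i_0}/T_{i_0+m}$ is flat over $\O_{\widetilde C}/t^m$ for every $m$, with special fiber $F_{i_0}$. Thus $t$ is not nilpotent on the scheme of $\La'$-quotients of $T_{i_0}$ with the Hilbert polynomial of $F_{i_0}$. The generic fiber of this scheme is therefore nonempty. By the choice of $T$ we get $\theta(F_{i_0})\ge0$, and so $F_{i_0}=0$. We replace $\widetilde T$ by $T_{i_0}$, which does not change the other fibers.

We may now assume that $\theta\ge0$ on all quotients of all fibers of $\widetilde T$. These fibers have dimension at most one, so they lie in $\cT$. The fibers of $\pi_*\widetilde T$ are iterated extensions of them. Hence $\pi_*\widetilde T$ is positive.

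Its generic fiber is $T\subset E_\eta\otimes K$, where $\eta$ is the generic point of $C_0$. A suitable $k(C_0)$-linear map $K\to k(C_0)$ gives a nonzero homomorphism $T\to E_\eta$. Clearing denominators, we obtain a nonzero homomorphism $\mathcal{J}\otimes\pi_*\widetilde T\to E$ for some ideal $\mathcal{J}\subset\O_Y$. Its image is a nonzero positive submodule of $E$, which is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{s.proof}

Let $P$ be the lattice of Proposition \ref{lattice}. Put $\Phi=\Phi_P$, and let $\Psi$ be its right adjoint. We begin with the images of the simple modules.

\begin{prop}\label{fibers}
There is a finite set $\Sigma\subset C$ with the following property. Put $\epsilon(y)=1$ for $y\in\Sigma$ and $\epsilon(y)=0$ otherwise. If $S$ is a simple module at $y$, then $\Phi(S)$ lies in degrees $[-1-\epsilon(y),0]$, and
\[ \cH^0(\Phi S)\in\cT,\qquad \cH^{-1-\epsilon(y)}(\Phi S)\in\cT^\perp. \]
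\end{prop}

\begin{proof}
We have $\Phi(S)=S\Lt_\La P$. It lies in nonpositive degrees, and $\cH^0(\Phi S)$ is a quotient of $P_y$, so it is in $\cT$. If $y\in U$ there is no other cohomology. Assume $y\in C$. By Lemma \ref{duality},
\[ \cH^{i-3}(\Phi S)=\sExt^i_\La(S^\dagger,P). \]

Let $L$ be a coherent left $\La$-module supported on $C$. Then $\R\sHom_\La(L,\R j_*B)=0$. The cone of $\cK\to\R j_*B$ lies in positive degrees, so $\sHom_\La(L,\cK)=\sExt^1_\La(L,\cK)=0$. Therefore
\begin{equation}\label{socle}
\sHom_\La(L,P)=0,\qquad\sExt^1_\La(L,P)=\sHom_\La(L,R).
\end{equation}
Taking $L=S^\dagger$, we see that $\Phi(S)$ lies in degrees $[-2,0]$. We also see that $\cH^{-2}(\Phi S)$ embeds in $R$, by evaluation at a generator of $S^\dagger$. It is killed by the maximal ideal $\mathfrak{m}_y$, so any submodule of it that lies in $\cT$ is positive, and hence zero. Thus $\cH^{-2}(\Phi S)\in\cT^\perp$. This is all that is required at points of $\Sigma$.

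Now take $L=\La/\mathcal{I}_C\La$. By \eqref{socle}, the coherent module $E=\sExt^1_\La(L,P)$ is a submodule of $R$, so Lemma \ref{langton} applies to it. Choose the finite set $\Sigma$ so that three conditions hold at each $y\in C\setminus\Sigma$:
\begin{itemize}
\item $C$ is a smooth curve at $y$;
\item $L$, $E$ and $\sExt^2_\La(L,P)$ are flat over $C$ at $y$;
\item $E_y$ is negative.
\end{itemize}
At such a point, a uniformizer $t$ of $C$ gives a local resolution $0\to L\xrightarrow{t}L\to\La/\mathfrak{m}_y\La\to0$. The long exact sequence shows that
\[ \sExt^1_\La(\La/\mathfrak{m}_y\La,P)=0,\qquad\sExt^2_\La(\La/\mathfrak{m}_y\La,P)=E_y. \]
By the first equality and \eqref{socle}, no nonzero section of $R$ is killed by $\mathfrak{m}_y$. So $\sExt^1_\La(L',P)=0$ for every module $L'$ of finite length at $y$. In particular $\cH^{-2}(\Phi S)=0$. Taking for $L'$ the kernel of a surjection $\La/\mathfrak{m}_y\La\to S^\dagger$, we find that $\cH^{-1}(\Phi S)$ embeds in $E_y$. Hence it lies in $\cT^\perp$.
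\end{proof}

\begin{cor}\label{range}
If $T$ and $S$ are simple modules at $y_1$ and $y_2$, then $\Hom(\Phi S,\Phi T[i])=0$ unless $-\epsilon(y_1)\le i\le3+\epsilon(y_2)$.
\end{cor}

\begin{proof}
For $i<-1-\epsilon(y_1)$ the group vanishes for degree reasons. For $i=-1-\epsilon(y_1)$ it consists of the maps from $\cH^0(\Phi S)\in\cT$ to $\cH^i(\Phi T)\in\cT^\perp$, so it vanishes again. Since $\cT^\perp$ is preserved by $\otimes\,\omega_{\La'}$, the same argument shows that $\Hom(\Phi T,\Phi S\otimes\omega_{\La'}[3-i])=0$ for $3-i<-\epsilon(y_2)$. Now apply Lemma \ref{duality}(2).
\end{proof}

Let $Q$ be the convolution of $P$ with $P^R$, which is a kernel for $\Psi\Phi$. Let $\Delta$ be the bimodule $\La$, placed on the diagonal of $Y\times Y$.

\begin{prop}\label{diagonal}
$Q\cong\Delta$.
\end{prop}

\begin{proof}
If $(y_1,y_2)$ is in the support of $Q$, then $\Gamma_{y_1}$ meets $\Gamma_{y_2}$. So the support lies in the union of the diagonal and $C\times C$. Over $U$ the kernels $P$ and $P^R$ are $B$ and $B^{-1}$. Hence $Q\cong\Delta$ on the complement of $C\times C$.

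Let $\xi\in C\times C$ be a point of codimension $c$ in $Y\times Y$. Let $(y_1,y_2)$ be a general closed point of its closure, and put $\epsilon_i=\epsilon(y_i)$. If $\epsilon_i=1$, then the $i$-th projection of $\xi$ is a closed point. Since $\dim C\le1$, this gives
\begin{equation}\label{codim}
c\ge4+\epsilon_1+\epsilon_2,\qquad\text{and}\quad c\ge5+\epsilon_1\ \text{ if $\xi$ is on the diagonal.}
\end{equation}
For simple modules $T$ at $y_1$ and $S$ at $y_2$ we have
\[ T\Lt_\La Q\Lt_\La S^\dagger=\R\Hom(S,\Psi\Phi T)[3]=\R\Hom(\Phi S,\Phi T)[3]. \]
By Corollary \ref{range}, this complex lies in degrees $[-3-\epsilon_1,\epsilon_2]$. Lemma \ref{amplitude} and \eqref{codim} now give three vanishing statements.
\begin{enumerate}
\item[(a)] $\cH^i(Q)_\xi=0$ for $i>\epsilon_2$.
\item[(b)] $H^i_\xi(Q)=0$ for $i\le\epsilon_2$.
\item[(c)] $H^1_\xi(Q)=0$ if $\xi$ is on the diagonal.
\end{enumerate}

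If $\cH^i(Q)$ is the lowest nonzero cohomology sheaf and $\xi$ is one of its associated points, then $H^i_\xi(Q)\ne0$. So (b) shows that $Q$ has no cohomology in negative degrees, and that $\cH^0(Q)$ has no associated point in $C\times C$. The sheaf $\La$ is the direct image of $\La|_U$, because it is maximal Cohen--Macaulay. Therefore the isomorphism away from $C\times C$ extends to an inclusion $\cH^0(Q)\subset\Delta$.

Suppose the inclusion is strict, and let $\xi$ be a generic point of the support of the quotient. Then $\xi$ is on the diagonal, and we have injections
\[ 0\ne H^0_\xi(\Delta/\cH^0(Q))\hookrightarrow H^1_\xi(\cH^0(Q))\hookrightarrow H^1_\xi(Q). \]
This contradicts (c). So $\cH^0(Q)=\Delta$.

By (a), it remains to show that $\cH^1(Q)=0$. If not, let $\xi$ be a generic point of its support. Then $\epsilon_2=1$ by (a). Consider the exact sequence
\[ H^1_\xi(Q)\to H^0_\xi(\cH^1(Q))\to H^2_\xi(\Delta). \]
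The first term vanishes by (b). The last term vanishes if $\xi$ is off the diagonal. If $\xi$ is on the diagonal, then it is a closed point because $\epsilon_2=1$, and $\Delta$ has depth three there. So the last term vanishes in both cases. The middle term is nonzero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{diagonal}, $\Psi\Phi$ is isomorphic to the identity. For an adjoint pair, the existence of any such isomorphism forces the unit to be invertible \cite[Lemma A1.1.1]{J}. So $\Phi$ is fully faithful.

In the crepant case, Proposition \ref{lattice} and \eqref{adjoints} give $P^L\cong P^R$. Thus $\Psi$ is also left adjoint to $\Phi$. For $N\in\D(\La')$, form the triangle
\[ \Phi\Psi N\to N\to N_0\to\Phi\Psi N[1]. \]
We have $\Psi N_0=0$, so the last map vanishes and $N_0$ is a summand of $N$. Moreover $N_0|_U=0$, since $\Phi$ is an equivalence over $U$. If $N=\La'(m)$, then $N$ is a torsion free sheaf, and so $N_0=0$. Hence every $\La'(m)$ is in the image of $\Phi$. For general $N$, the object $N_0$ is therefore right orthogonal to all shifts of all the $\La'(m)$. Since $\O(1)$ is ample, $N_0=0$. So $\Phi$ is an equivalence.
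\end{proof}

\begin{rmk}\label{four}
The count in Proposition \ref{diagonal} has no slack. For fourfolds that agree in codimension one, $C\times C$ can still have codimension four, while Serre duality allows complexes of length four. Indeed, for the Mukai flop of a plane, the structure sheaf of the graph does not give an equivalence \cite{K1,Na}.
\end{rmk}

\section{Application to Segal's principle}\label{s.app}

We first consider varieties. A birational map $X\dashrightarrow X'$ of smooth threefolds is a \emph{K-equivalence} if the closure of its graph is proper over both sides and $p^*K_X=q^*K_{X'}$ on the normalization $\Gamma^\nu$. Here $K_X$ and $K_{X'}$ are the divisors of the same rational $3$-form.

\begin{cor}\label{keq}
Let $X\dashrightarrow X'$ be a K-equivalence of smooth threefolds. If $\alpha\in\Br(X)$ and $\alpha'\in\Br(X')$ agree at the generic point, then $\D(X,\alpha)\cong\D(X',\alpha')$. In particular $\D(X)\cong\D(X')$.
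\end{cor}

\begin{proof}
Since $X$ is smooth, a prime divisor of $\Gamma^\nu$ is contracted by $p$ exactly when it has positive coefficient in $K_{\Gamma^\nu}-p^*K_X$. The same holds for $q$. So $p$ and $q$ contract the same divisors, and the birational map is an open immersion on an open set $U$ with $\dim(X\setminus U)\le1$.

Represent $\alpha,\alpha'$ by Azumaya algebras $\La,\La'$. They are Morita equivalent on $U$, because $\Br(U)$ injects into the Brauer group of the function field. We have $\omega_{\La'}\cong\La'\otimes\omega_{X'}$, and $q^*K_{X'}=p^*K_X$ has degree zero on curves contracted by $p$. So Theorem \ref{main}(2) applies.
\end{proof}

A birational map of smooth projective varieties identifies their spaces of regular top forms. If both canonical bundles are trivial, it is therefore a K-equivalence. This proves Corollary \ref{cy}.

The next statement compares a noncommutative resolution with a commutative one. The base need not be affine, and the resolution is not assumed to be a moduli space.

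\begin{cor}\label{mckay}
Let $\La$ be a smooth order on a threefold $Y$ that is Azumaya in codimension one. Let $f:X\to Y$ be a projective resolution, and let $\alpha\in\Br(X)$ have the same generic class as $\La$. If $-K_X$ is $f$-nef, then $\D(\La)$ embeds fully faithfully in $\D(X,\alpha)$. If $f$ is crepant, the two categories are equivalent.
\end{cor}

\begin{proof}
Apply Theorem \ref{main}, with $U$ the open set where $\La$ is Azumaya and $f$ is an isomorphism.
\end{proof}

Both sides may also be noncommutative, with no commutative resolution available.

\begin{cor}
Let $Y$ and $Y'$ be birational projective threefolds with trivial canonical sheaves. Assume that $Y$ has canonical singularities and $Y'$ has terminal singularities. Let $\La,\La'$ be smooth orders on them that are Azumaya in codimension one and have the same generic Brauer class. Then $\D(\La)\cong\D(\La')$.
\end{cor}

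\begin{proof}
The volume form of $Y$ has no poles on $\Gamma^\nu$, so it is a volume form of $Y'$. It vanishes along every divisor that is exceptional over $Y'$, and along no divisor of $Y$. Hence the birational map is an open immersion on an open set $U$ with $\dim(Y\setminus U)\le1$. We may shrink $U$ so that it is smooth and both orders are Azumaya on it. They are then Morita equivalent on $U$. The reduced trace identifies $\omega_{\La'}$ with $\La'$ in codimension one, and hence everywhere, since both are reflexive. Now apply Theorem \ref{main}(2).
\end{proof}

In the same way, Theorem \ref{main}(1) applies to each birational step of a minimal model program that stays among smooth orders. Suppose that $g:Y'\to Y_0$ is projective and birational with $-K_{\La'}$ $g$-nef, and that $Y\to Y_0$ is projective and small, or an isomorphism. Then every exceptional curve lies in a fiber of $g$. So if a smooth order $\La$ on $Y$ is Morita equivalent to $\La'$ outside a curve in $Y$, then $\D(\La)$ embeds in $\D(\La')$.

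Finally we add a potential. Let $G$ be the trivial group or $\mathbb{G}_m$, acting on $Y$ and on $\La$, and let $W\ne0$ be a semi-invariant function on $Y$. Write $\Sg^G(\La,W)$ for the bounded derived category of coherent equivariant $\La/W\La$-modules, modulo perfect complexes. For $\La=\O_Y$ this is the singularity category of the zero fiber, which is another model for the category of matrix factorizations \cite{Or,PV}. The graded D-branes of \cite{Se,Sh} correspond to taking for $G$ the R-charge group modulo $\pm1$.

\begin{cor}
In the situation of Theorem \ref{main}(2), suppose that $G$ acts compatibly on $Y,Y',U,\La,\La'$ and the Morita bimodule. Let $W,W'$ be nonzero semi-invariant functions on $Y,Y'$ that agree on $U$. Then
\[ \Sg^G(\La,W)\cong\Sg^G(\La',W'). \]
In particular, an equivariant K-equivalence of smooth threefolds that identifies the potentials induces an equivalence of these categories.
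\end{cor}

\begin{proof}
We use the base change argument of \cite{BP}. Since $G$ is connected, it preserves Hilbert polynomials, and hence the class of positive lattices. So $P$ is an equivariant subsheaf of $\cK$. The kernels $P$ and $P^R$ define adjoint functors $\Phi,\Psi$ on the unbounded derived categories of equivariant quasicoherent modules. These are inverse equivalences, since this can be checked after forgetting $G$, and there on compact objects.

The functions $W$ and $W'$ agree on $\Gamma$ and act injectively on $P$. Let $\Phi_0$ be the functor with kernel $P/WP$ between the unbounded derived categories of the zero fibers. It preserves sums, so it has a right adjoint $\Psi_0$. Write $i$ for the inclusion of either zero fiber. We have $\Phi_0\mathbf{L}i^*\cong\mathbf{L}i^*\Phi$. The associated base change map $\Phi i_*\to i_*\Phi_0$ is an isomorphism, because $P/WP=(\La/W\La)\Lt_\La P$. Passing to right adjoints in the first isomorphism gives $i_*\Psi_0\cong\Psi i_*$.

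Under these identifications, $i_*$ carries the unit and counit of $(\Phi_0,\Psi_0)$ to those of $(\Phi,\Psi)$. Since $i_*$ is conservative, $\Phi_0$ is an equivalence. It matches the bounded coherent complexes on the two sides, as this condition can be tested after applying $i_*$. It also matches the perfect complexes, as these are the compact objects. So it induces an equivalence of the quotients.
\end{proof}

\end{document}
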